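\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\sech}{sech}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\df}{def}
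\DeclareMathOperator*{\res}{res}

\title{Soliton condensates and the semiclassical limit of the focusing\\ Nonlinear Schr\"odinger equation at all times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the semiclassical limit of the focusing nonlinear Schr\"odinger equation with initial datum $\sech x$ at every point of space-time, past any number of caustics. The solution stays locally bounded as the dispersion tends to zero. Near each point, all its limits on the scale of the oscillations are finite-gap solutions, possibly degenerate, and their Riemann surface depends only on that point. The conserved densities converge weakly, and the surfaces obey the Whitham equations globally in time. This establishes the finite-gap picture proposed by Miller and Kamvissis for this datum. We prove the same statements for $N$-soliton condensates with uniformly spaced eigenvalues, at distances and times of order $N$. No $g$-function or band structure is assumed. The limit is characterized by a potential-theoretic problem that has exactly one solution.
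\end{abstract}

\section{Introduction}

We study the focusing Nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{eq:NLS}
i\epsilon\,\partial_t\psi=-\frac{\epsilon^2}{2}\partial_x^2\psi-|\psi|^2\psi,\qquad \epsilon=\frac1N,
\end{equation}
as $N\to\infty$. In the fast variables $X=Nx$, $T=Nt$ it becomes the equation with $\epsilon=1$. It expresses the compatibility of the Zakharov--Shabat system \cite{ZS}
\begin{equation}\label{eq:Lax}
\epsilon\,\partial_x\Phi=L\Phi,\qquad \epsilon\,\partial_t\Phi=V\Phi,
\end{equation}
where $\sigma_1,\sigma_2,\sigma_3$ denote the Pauli matrices and
\[
L=-iz\sigma_3+Q,\qquad V=zL+\frac i2\sigma_3(\epsilon Q_x-Q^2),\qquad Q=\begin{pmatrix}0&\psi\\-\bar\psi&0\end{pmatrix}.
\]

The limit $N\to\infty$ has two readings. A fixed bell-shaped initial datum contains of the order of $N$ solitons, so the semiclassical limit is a problem about many solitons. Conversely, \eqref{eq:NLS} describes a dense gas of $N$ solitons on the scale of its own size.

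For the KdV equation, Lax and Levermore \cite{LL} obtained the corresponding limit for all times from a convex minimization problem. The defocusing NLS equation admits a similar theory \cite{JLM}. In the focusing case the modulation equations are elliptic, and the minimization is replaced by a max-min problem over unknown contours in the complex plane. The computations of Miller and Kamvissis \cite{MK} for $\psi(x,0)=\sech x$ nevertheless suggest an orderly picture: the solution is everywhere a modulated finite-gap wave, whose genus changes across a sequence of caustics. To the best of our knowledge, this has remained unproved at general times, as has the boundedness of the solution uniformly in $\epsilon$.

In this paper we prove these statements for $\sech x$, and also for the uniformly spaced soliton condensates of Gkogkou, Mazzuca and McLaughlin \cite{GMM}. Section \ref{sec:setup} describes the two families, reviews earlier work and states the results. In Section \ref{sec:shift} we derive a difference equation in the spectral parameter, and in Section \ref{sec:bounds} we use it to prove uniform bounds. Section \ref{sec:limit} formulates and solves the problem that determines the limit. The main theorem is proved in Section \ref{sec:solution}, and the Whitham equations in Section \ref{sec:whitham}. Appendix \ref{app} contains three elementary lemmas.

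\section{Soliton condensates and semiclassical solutions}\label{sec:setup}

\subsection{Direct and inverse scattering}

We recall some standard facts about Schwartz solutions of \eqref{eq:NLS}; see \cite{FT}. Let $\theta=zx+z^2t$. The system \eqref{eq:Lax} has Jost solutions $\phi_1=\mu_1e^{-iN\theta}$ and $\phi_2=\mu_2e^{iN\theta}$, where $\mu_1\to e_1$ as $x\to-\infty$ and $\mu_2\to e_2$ as $x\to+\infty$. The vectors $\mu_i$ are holomorphic in $\C_+$, continuous up to $\R$, and tend to $e_i$ as $z\to\infty$. They have length one for real $z$, so $|\mu_i|\le1$ in $\C_+$. Set
\[
a=\det(\mu_1,\mu_2),\qquad M=(m_1,m_2)=(\mu_1/a,\ \mu_2),\qquad \Psi=Me^{-iN\theta\sigma_3}.
\]
Then $a$ is independent of $(x,t)$, $\det M=1$, and
\begin{equation}\label{eq:trivial}
\|M^{\pm1}\|\le\sqrt2/|a|\qquad\text{in }\C_+.
\end{equation}
We extend $M$ to $\C_-$ by $M(\bar z)=\sigma_2\overline{M(z)}\sigma_2$. On $\R$ it has the jump
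\begin{equation}\label{eq:jump}
M_+=M_-\begin{pmatrix}1+|r|^2&\bar re^{-2iN\theta}\\ re^{2iN\theta}&1\end{pmatrix},
\end{equation}
where $r$ is the reflection coefficient. At a simple zero $\lambda_j$ of $a$ one has $\res_{\lambda_j}\Psi e_1=c_j\Psi(\lambda_j)e_2$, with norming constant $c_j$. As $z\to\infty$, $M$ has a complete asymptotic expansion $I+O(1/z)$, which may be differentiated in $x$.

The Riccati equation $\epsilon\fm_x=2iz\fm-\bar\psi-\psi\fm^2$ has a unique formal solution $\fm=\bar\psi/(2iz)+\cdots$. It generates the conserved densities $I_k$ and their fluxes $J_k$:
\begin{equation}\label{eq:dens}
i(L_{11}+L_{12}\fm)=z+\sum_{k\ge1}I_kz^{-k},\qquad i(V_{11}+V_{12}\fm)=z^2+\sum_{k\ge1}J_kz^{-k}.
\end{equation}
These are polynomials in $(\epsilon\partial_x)^j\psi$ and their conjugates. They satisfy $\partial_tI_k=\partial_xJ_k$, and $I_1=|\psi|^2/2$.

\subsection{The two families and earlier work}

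\begin{assumption}\label{ass}
The solution $\psi_N$ of \eqref{eq:NLS} is one of the following.
\begin{itemize}
\item[(S)] The solution with $\psi_N(x,0)=\sech x$, for any real $N\ge1$. Here we set $\Gamma=[0,i]$, $\delta=i$ and $\cR=\R^2$.
\item[(C)] The $N$-soliton solution with $r\equiv0$ and
\[
\lambda_j=-\bar A+\big(j-\tfrac12\big)\frac\delta N,\qquad c_j=h(\lambda_j),\qquad j=1,\dots,N.
\]
Here $\Re A>0$, $\Im A>0$, $\delta=2\Re A$, and $h$ is holomorphic and zero-free in a neighborhood of $\overline{\C_+}$. We set $\Gamma=[-\bar A,A]$ and $\cR=\R^2\setminus\big(\frac\pi\delta\mathbb Z\times\{0\}\big)$.
\end{itemize}
\end{assumption}

In case (S), Satsuma and Yajima \cite{SY} computed
\begin{equation}\label{eq:SY}
a(z)=\frac{\boldsymbol\Gamma(\frac12-iNz)^2}{\boldsymbol\Gamma(\frac12-iNz+N)\,\boldsymbol\Gamma(\frac12-iNz-N)},\qquad r(z)=-\frac{\sin\pi N}{a(z)\cosh\pi Nz},
\end{equation}
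where $\boldsymbol\Gamma$ is Euler's function. In both cases, therefore, the eigenvalues fill the segment $\Gamma$ with spacing $\delta/N$.

Case (S) with integer $N$ is the model problem of Kamvissis, McLaughlin and Miller \cite{KMM}. They proved theta-function asymptotics wherever a suitable $g$-function exists, constructed that function for small times, and introduced the max-min problem. Kamvissis and Rakhmanov \cite{KR} studied the maximizer under a hypothesis on its contact with $\Gamma$. Their work was later revisited on a multi-sheeted surface. Lyng and Miller \cite{LM} found, by formal and numerical arguments, that the second caustic already requires contours crossing $\Gamma$ and additional interpolants of the norming constants. Tovbis, Venakides and Zhou \cite{TVZ} reached all times for a related family without eigenvalues. Bertola and Tovbis \cite{BT} described the breathers that appear at a first gradient catastrophe.

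Case (C) is the condensate of \cite{GMM} with uniform density. That paper finds an elliptic wave for bounded $(X,T)$, which in our variables is the single point $(0,0)$. Global asymptotics for a Toda condensate are studied in \cite{MP}, and semiclassical turbulence is related to soliton gases in \cite{CE}. Bounds uniform in $N$ cannot follow from the size of the eigenvalues alone, because suitable norming constants produce an amplitude of order $N$ \cite{GMM2}.

\subsection{Statement of the results}

Let $P$ be a monic real polynomial with simple non-real roots. We allow $P=1$.

\begin{definition}\label{def}
A solution $\varphi(X,T)$ of \eqref{eq:NLS} with $\epsilon=1$ is \emph{finite-gap with curve $w^2=P(z)$} if there are a traceless matrix polynomial $\cL(z;X,T)=z^n\sigma_3+\cdots$ and a scalar polynomial $S(z)$ such that
\[
\partial_X\cL=[L,\cL],\qquad \partial_T\cL=[V,\cL],\qquad \cL^2=S^2P\cdot I.
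\]
\end{definition}

For $S=1$ these are the classical theta-function solutions of genus $\frac12\deg P-1$ \cite{BBEIM}, or zero if $P=1$. The factor $S$ allows degenerations, such as breathers on that background. In view of \cite{BT}, a statement that covers the caustics has to allow them.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass} the following hold.
\begin{enumerate}
\item[(i)] For all $j,k\ge0$, the functions $(\epsilon\partial_x)^j(\epsilon\partial_t)^k\psi_N$ stay bounded on compact subsets of $\cR$ as $N\to\infty$.
\item[(ii)] For every $(x,t)\in\cR$ there is a polynomial $P(z;x,t)$ as above with the following property. If $N\to\infty$ and $(x_N,t_N)\to(x,t)$, then the functions
\[
(X,T)\mapsto\psi_N(x_N+X/N,\ t_N+T/N)
\]
are precompact in $C^\infty_{\rm loc}(\R^2)$, and every limit point is finite-gap with curve $w^2=P(z;x,t)$.
\item[(iii)] The degrees of $P$ and of $\cL$ are bounded on compact subsets of $\cR$. On an open dense subset of $\cR$, the degree of $P$ is locally constant and its roots are continuous.
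\end{enumerate}
\end{theorem}

The polynomial $P$ is computed from the unique solution of Problem \ref{prob}; see \eqref{eq:disc}. In case (C) it does not depend on $h$.

Let $\Sigma$ be the compact Riemann surface of $\sqrt P$, with points $\infty^\pm$ over infinity. If $P=1$, it is the Riemann sphere with the single point $\infty^+$. Let $dp$ and $dq$ be the differentials on $\Sigma$ that have real periods, are holomorphic away from $\infty^\pm$, and there equal $\pm(1+O(z^{-2}))dz$ and $\pm(2z+O(z^{-2}))dz$. Near $\infty^+$ we write their primitives as
\[
p=z+\sum_{k\ge1}p_k(x,t)z^{-k},\qquad q=z^2+\sum_{k\ge1}q_k(x,t)z^{-k}.
\]

\begin{theorem}\label{thm:whitham}
Under Assumption \ref{ass}, $I_k[\psi_N]\to p_k$ and $J_k[\psi_N]\to q_k$ weakly-$*$ in $L^\infty_{\rm loc}(\cR)$ as $N\to\infty$. In particular $|\psi_N|^2\rightharpoonup2p_1$. The Whitham equations
\begin{equation}\label{eq:whitham}
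\partial_tp_k=\partial_xq_k,\qquad k\ge1,
\end{equation}
hold in the sense of distributions on all of $\cR$.
\end{theorem}

\begin{remark}
We do not compute the phases of the finite-gap waves, the caustics, or the set where $S\ne1$ is needed. The equal spacing of the eigenvalues is essential in the proofs, so general analytic data are not covered.
\end{remark}

\section{The difference equation}\label{sec:shift}

Let
\[
U(z)=\frac1{|\delta|}\int_\Gamma\log\Big|\frac{z-\lambda}{z-\bar\lambda}\Big|\,|d\lambda|.
\]
This function is continuous, vanishes on $\R$, and is $O(1/|z|)$. By Stirling's formula in case (S), and by Riemann sums in case (C), $N^{-1}\log|a|\to U$ locally uniformly in $\overline{\C_+}\setminus\Gamma$. In case (S) the convergence also holds on $\{\Re z\neq0\}$.

\begin{lemma}\label{lem:ext}
Let $(x,t)$ range over a bounded set. There are $R_0,\rho_0,C_0>0$ such that $M|_{\C_+}$ continues holomorphically to $\cE=\{|z|>R_0,\ \Im z>-\rho_0\}$. For this continuation set $\kappa=\log(|m_1||m_2|)\ge0$. Uniformly on compact subsets of $\cE$, as $N\to\infty$,
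\[
\big|N^{-1}\log|m_i(z)|\big|\le C_0/|z|+o(1),\qquad\text{and}\qquad \kappa(z)=\kappa(\bar z)+o(1)\ \text{ if }\Im z<0.
\]
\end{lemma}

\begin{proof}
For $M$ itself, in either half-plane, the estimates follow from \eqref{eq:trivial}, $\det M=1$ and the reflection symmetry. This settles case (C), where $M$ is rational.

In case (S) the continuation below $\R$ is $M$ times the continued jump matrix \eqref{eq:jump}. By \eqref{eq:SY}, this matrix is $I+O(e^{-N|z|})$ for $|\Im z|<\rho_0$ and $|z|>R_0$, if $\rho_0$ is small and $R_0$ is large. Since $\|M\|^2e^{-N|z|}\to0$ there, it changes the length of each column by a factor $1+o(1)$.
\end{proof}

Write $z^\pm=z\pm\delta/(2N)$. Equal spacing allows us to compare $\Psi(z^+)$ with $\Psi(z^-)$. This device is familiar for discrete Riemann--Hilbert problems \cite{Bor} and discrete Coulomb gases \cite{BGG}. Define
\[
\text{(S):}\quad \varpi=z+z^{-1},\ \ \Lambda=\diag(z,-\varpi);\qquad\quad
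\text{(C):}\quad \varpi=(z^2-A^2)(z^2-\bar A^2),\ \ \Lambda=\varpi I.
\]

\begin{lemma}\label{lem:shift}
There are diagonal matrices $\Lambda_N\to\Lambda$ and matrices $\cA_N(z;x,t)$ such that
\begin{equation}\label{eq:A}
\cA_N(z)=\Psi(z^+)\Lambda_N(z)\Psi(z^-)^{-1}\qquad\text{for }z^\pm\in\C_+\cup\cE.
\end{equation}
In case (S), $\cA_N$ is entire and $\cA_N(\bar z)^*=\cA_N(z)$. In case (C), $\cA_N$ is holomorphic off $\R$ and $\cA_N(\bar z)=\sigma_2\overline{\cA_N(z)}\sigma_2$. On compact subsets of $\R$ its two boundary values are $O(1)$ and differ by $O(1/N)$.
\end{lemma}

\begin{proof}
Fix an eigenvalue $\lambda_*$ and let
\[
y_N(z)=\exp\big(2\pi iN(z-\lambda_*)/\delta\big).
\]
Then $y_N(z^+)=y_N(z^-)$, and $y_N-1$ has a simple zero at each eigenvalue. In both cases we also construct a matrix $Y_N$ on $\C_+$, to be used in Section \ref{sec:limit}, with
\begin{equation}\label{eq:Y}
Y_N(z^+)=\varpi(z)^{-1}\cA_N(z)\,Y_N(z^-).
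\end{equation}

\emph{Case (S).} At $t=0$ consider
\begin{equation}\label{eq:B}
\cB(x;z)=\begin{pmatrix}ze^x&i\\-i&-ze^{-x}\end{pmatrix}=z\sinh x\;I+i\cosh x\;L(z).
\end{equation}
It commutes with $L(z)$, and $2\cB_x=\sigma_3\cB+\cB\sigma_3$. Hence $\epsilon\cB_x=L(z^+)\cB-\cB L(z^-)$, so $\cB$ maps solutions at $z^-$ to solutions at $z^+$. As $x\to-\infty$, the two components of $\mu_1(z^-)$ are asymptotic to $1$ and $e^x/(iz)$. Therefore $\cB\phi_1(z^-)$ decays, and its first component shows that $\cB\phi_1(z^-)=\varpi\phi_1(z^+)$.

The symmetries $\phi_2(x)=\sigma_1\phi_1(-x)$ and $\sigma_1\cB(-x)\sigma_1=-\cB(x)$ give $\cB\phi_2(z^-)=-\varpi\phi_2(z^+)$. Taking determinants, $a(z^+)/a(z^-)=z/\varpi$. Thus $\cB\Psi(z^-)=\Psi(z^+)\Lambda$ at $t=0$.

Let $\Phi$ solve \eqref{eq:Lax} with $\Phi(0,0;z)=I$. It is entire in $z$, and $\Phi(\bar z)^*=\Phi(z)^{-1}$. Then
\[
\cA_N=\Phi(x,t;z^+)\,\cB(0;z)\,\Phi(x,t;z^-)^{-1}
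\]
has the stated properties, with $\Lambda_N=\Lambda$. By the symmetry, $\phi_1(\lambda_*)=b_*\phi_2(\lambda_*)$ with $b_*=\pm1$. The matrix
\[
Y_N=\big(\phi_1,\ b_*e^{\pi N(z-\lambda_*)}\phi_2\big)
\]
satisfies \eqref{eq:Y}. Its columns agree at $\lambda_*$, and hence at every eigenvalue.

\emph{Case (C).} Let $Y_N=\Psi\diag(1,2\pi iNh/\delta)$. By the residue conditions,
\[
Y_N\begin{pmatrix}1&0\\-(y_N-1)^{-1}&1\end{pmatrix}
\]
is holomorphic and invertible at every eigenvalue. The second factor is periodic. So $Y_N(z^+)Y_N(z^-)^{-1}$ is regular in $\C_+$ unless exactly one of $z^\pm$ is an eigenvalue. This happens only at $z=A$ and $z=-\bar A$, where there are at most simple poles.

Take $\Lambda_N=\varpi\diag(1,h(z^+)/h(z^-))$ in $\C_+$, and extend $\Lambda_N$ and $\cA_N$ to $\C_-$ by reflection. The claims on $\R$ hold because $\Psi(z^\pm)$ is unitary there.
\end{proof}

In terms of $M$, formula \eqref{eq:A} reads
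\begin{equation}\label{eq:AM}
\cA_N(z)=M(z^+)\diag\big(d_1+o(1),\,d_2+o(1)\big)M(z^-)^{-1},\qquad \diag(d_1,d_2)=\Lambda e^{-i\delta(x+2tz)\sigma_3}.
\end{equation}
The ratio $\omega=d_2/d_1$ equals $-(1+z^{-2})e^{-2(x+2tz)}$ in case (S) and $e^{2i\delta(x+2tz)}$ in case (C). The points removed from $\cR$ are exactly those at which $\omega\equiv1$.

\section{Uniform bounds}\label{sec:bounds}

Let $K_N=M\sigma_3M^{-1}$, whose norm is comparable to $e^{\kappa}$. The bound \eqref{eq:trivial} only gives $\kappa=O(N)$. However, $K_N$ obeys a maximum principle outside a large disk, while $\cA_N$ obeys one inside it. We compare the two on large circles with the following lemma, proved in Appendix \ref{app}.

\begin{lemma}\label{lem:two}
Let $f_1,f_2$ be smooth and subharmonic on the disk $|z-z_*|\le\rho$, with $|f_i|\le\eta$. There is a point $z_0$ with $|z_0-z_*|\le\rho/2$ such that, for all $z,\zeta$ in the disk,
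\begin{align}
f_1(z)+f_2(\zeta)&\le f_1(z_0)+f_2(z_0)+120\,\tfrac\eta\rho\,\big(|z-z_*|+|\zeta-z_*|\big),\label{eq:two1}\\
f_i(z)&\le f_i(z_0)+140\,\tfrac\eta\rho\,|z-z_0|,\qquad i=1,2.\label{eq:two2}
\end{align}
\end{lemma}

\begin{proposition}\label{prop:bound}
Let $(x_0,t_0)\in\cR$. There is $R$ such that, uniformly for $(x,t)$ near $(x_0,t_0)$ and as $N\to\infty$, $K_N$ is bounded on $\{|z|\ge R\}$ and $\cA_N$ is bounded on each compact subset of $\C$.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of a circle.} There are $c>0$, $0<\rho<\min(1,\rho_0)/2$ and arbitrarily large $R$ such that, at $(x_0,t_0)$,
\begin{equation}\label{eq:gap}
|\omega-1|>2c\,(1+|\omega|)\qquad\text{for }\big||z|-R\big|\le\rho.
\end{equation}
Indeed, if $t_0=0$, then $\omega$ tends to a constant different from $1$. If $t_0\neq0$, the inequality holds for large $z$ outside small disks centered on an arithmetic progression.

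Fix such an $R$, large in terms of $c,\rho,\delta,C_0$ and $R_0$. Then \eqref{eq:gap} persists near $(x_0,t_0)$. Set
\[
k(s)=\sup\{\kappa(z):|z|\ge s,\ \Im z\ge0\},\qquad b(s)=\sup_{|z|\le s}\|\cA_N(z)\|.
\]
For each $N$ and $s\ge R$ these are finite. Below we apply Lemma \ref{lem:two} to $f_i=N^{-1}\log|m_i|$, with $\Im z_*\ge0$ and $|z_*|\ge R$. By Lemma \ref{lem:ext} we may take $\eta=2C_0/R$ when $N$ is large.

\emph{Step 2: $e^{k(R)}\le C(1+b(2R))$.} Let $|z_*|=R$. By \eqref{eq:two1}, $\kappa(z_*)\le\kappa(z_0)$. By \eqref{eq:two2}, $|m_i|\le e|m_i(z_0)|$ on the disk of radius $\rho/(140\eta N)$ about $z_0$. The Schwarz lemma gives
\[
|m_i(z_0+\delta/N)-m_i(z_0)|\le 600\,|\delta|\,\tfrac\eta\rho\,|m_i(z_0)|\le\tfrac c2\,|m_i(z_0)|,
\]
since $R$ is large. Evaluate \eqref{eq:AM} at $z_1=z_0+\delta/(2N)$. The rows of $M^{-1}$ have lengths $|m_2|$ and $|m_1|$, and $M\diag(1,\omega)M^{-1}-I$ has norm $|\omega-1|e^\kappa$. Hence
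\[
\|\cA_N(z_1)\|\ge|d_1|\Big(\big[\,|\omega-1|-(\tfrac c2+o(1))(1+|\omega|)\big]e^{\kappa(z_0)}-1\Big)\ge|d_1|\big(ce^{\kappa(z_*)}-1\big).
\]
This bounds $\kappa$ on the semicircle of radius $R$. On the real rays $|z|\ge R$ we have $\kappa=-\log|a|\le1$, and $\kappa\to0$ at infinity. Since $\kappa$ is subharmonic, the claim follows.

\emph{Step 3: $b(R')\le C(R')e^{k(2R)}$ for every $R'\ge3R$.} Let $|z_*|=R'$. By \eqref{eq:AM} and \eqref{eq:two1},
\[
\|\cA_N(z_*)\|\le C\big(|m_1(z_*^+)||m_2(z_*^-)|+|m_1(z_*^-)||m_2(z_*^+)|\big)\le Ce^{\kappa(z_0)}.
\]
By Lemma \ref{lem:ext}, $\kappa(z_0)\le k(2R)+1$ even if $\Im z_0<0$. The symmetry in Lemma \ref{lem:shift} extends the bound to the whole circle. Now apply the maximum principle to $\cA_N$, on the disk in case (S) and on each half-disk in case (C).

\emph{Step 4: conclusion.} Steps 2 and 3 give $k(R)\le k(2R)+C$. In the domain $\C_+\cap\{|z|>R\}$, the harmonic measure of the semicircle is at most an absolute constant $\vartheta<1$ on $\{|z|\ge2R\}$. Since $\kappa\le1$ on the real rays, $k(2R)\le\vartheta k(R)+1$. Thus $k(R)\le(C+1)/(1-\vartheta)$, and Step 3 bounds $\cA_N$.
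\end{proof}

\section{The limiting problem}\label{sec:limit}

Fix $(x,t)\in\cR$ and any sequence $N\to\infty$, $(x_N,t_N)\to(x,t)$. All functions are evaluated at $(x_N,t_N)$. We show that the exponential growth rate of $Y_N$ does not depend on the sequence.

A steepest descent analysis would choose, in each region of the plane, suitable combinations of the columns of $Y_N$. We keep all combinations whose coefficients are rational in $y_N$. Their growth rates form a non-archimedean norm, that is, a point of a tree \cite{GI}. This viewpoint is related to the use of harmonic maps into buildings in WKB theory \cite{KNPS}.

\subsection{Formulation}

Let $\Omega$ be $\C_+$ with the endpoints of $\Gamma$ removed. We use the conformal coordinates
\[
\sigma=N^{-1}\log|y_N(z)|,\qquad \tau=\Im(2\pi iz/\delta).
\]
They are independent of $N$. The line $\sigma=0$ contains $\Gamma$, and the shift by $\delta/N$ changes only $\tau$.

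Let $\K=\mathbb Q(y)$ and $\cO=\mathbb Q[y,y^{-1}]$. The units of $\cO$ are the nonzero monomials. For $f\in\K\setminus\{0\}$ set $\nu_z(f)=k\sigma(z)$, where $cy^k$ is the leading monomial of $f$, taken at $y=\infty$ if $\sigma\ge0$ and at $y=0$ if $\sigma\le0$. Set $\nu_z(0)=-\infty$. Then $N^{-1}\log|f(y_N)|\to\nu_z(f)$ in $L^1_{\rm loc}$, and locally uniformly where $\sigma\neq0$.

For $z\in\Omega\setminus\Gamma$ let $\cM_z=\cO^2$. For $z\in\Omega\cap\Gamma$ let $\cM_z\subset\K^2$ be the $\cO$-module with basis
\[
\text{(S):}\quad e_1,\ \ \frac{e_1-e_2}{y-1};\qquad\qquad\text{(C):}\quad e_1-\frac{e_2}{y-1},\ \ e_2.
\]
By the proof of Lemma \ref{lem:shift}, the vectors $Y_Nv(y_N)$ with $v\in\cM_z$ are holomorphic in a neighborhood of $z$ that is independent of $N$ and $v$.

Set $\varsigma=\pi\Re z$ and $D=U+\varsigma$ in case (S), and $\varsigma=D=0$ in case (C). Then $N^{-1}\log|\det Y_N|\to D$ off $\Gamma$. For $v,w\in\K^2$ define
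\[
[v,w]_z=D(z)+\nu_z(\det(v,w)),\qquad u^0_z(v)=\max\big\{\nu_z(v_1)+\Im\theta,\ \nu_z(v_2)-\Im\theta+\varsigma\big\}.
\]
If $(v,w)$ is an $\cO$-basis of $\cM_z$, then $[v,w]$ is harmonic near $z$. The only case to check is (S) with $z\in\Gamma$. There $[v,w]$ equals $U-\pi|\Re z|$ up to a multiple of $\sigma$, and the jumps of the normal derivatives cancel.

\begin{problem}\label{prob}
Find real functions $u_z(v)$, continuous in $z\in\Omega$ and indexed by $v\in\K^2\setminus\{0\}$, with the following properties. We set $u_z(0)=-\infty$.
\begin{enumerate}
\item $u_z(fv)=\nu_z(f)+u_z(v)$ and $u_z(v+w)\le\max\{u_z(v),u_z(w)\}$.
\item The infimum of $\df_z(v,w):=u_z(v)+u_z(w)-[v,w]_z$ over all bases $(v,w)$ of $\K^2$ is zero.
\item For $v\in\cM_{z_0}$, the function $z\mapsto u_z(v)$ is subharmonic near $z_0$.
\item $|u_z(v)-u_z^0(v)|\le|U(z)|$.
\end{enumerate}
\end{problem}

\begin{theorem}\label{thm:limit}
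Problem \ref{prob} has exactly one solution. For every $v\ne0$, the functions $u^N(v):=N^{-1}\log|Y_Nv(y_N)|$ converge to $u(v)$ in $L^1_{\rm loc}(\Omega)$.
\end{theorem}

Both parts of the proof use the following principle.
\begin{itemize}
\item[(MP)] A continuous function on $\Omega$ that lies between $0$ and $C|U|$, and is subharmonic where it is positive, vanishes identically.
\end{itemize}
Indeed, such a function is subharmonic on $\Omega$. It is bounded, so the endpoints of $\Gamma$ are removable, and it tends to zero on $\R\cup\{\infty\}$.

\subsection{Uniqueness}

Conditions 1 and 2 imply the duality
\begin{equation}\label{eq:dual}
u_z(v)=\sup_{w\neq0}\big([v,w]_z-u_z(w)\big).
\end{equation}
To see this, take a basis $(w_1,w_2)$ with small $\df_z$. Write $v=f_1w_1+f_2w_2$, ordered so that $u_z(f_1w_1)\ge u_z(f_2w_2)$. Then $0\le\df_z(v,w_2)\le\df_z(w_1,w_2)$.

Let $u,u'$ be two solutions. By \eqref{eq:dual},
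\[
F:=\sup_v\big(u(v)-u'(v)\big)=\sup_{v',w'}\big([v',w']-u'(v')-u(w')\big).
\]
The last expression is symmetric in $u$ and $u'$. Hence $F=\sup_v|u(v)-u'(v)|$, and $0\le F\le2|U|$. For any basis $(v,w)$ we claim that
\begin{equation}\label{eq:F}
F\le\max\{u(v)+u'(w),\ u(w)+u'(v)\}-[v,w],
\end{equation}
with equality whenever the two terms in the maximum differ. Use the identity
\[
\det(v',w')\det(v,w)=\det(v',v)\det(w',w)-\det(v',w)\det(w',v).
\]
Estimating each factor on the right by $\df\ge0$, for $u$ or for $u'$, gives \eqref{eq:F}. By \eqref{eq:dual} we can choose $v',w'$ so that the larger of the two resulting bounds is almost attained. If the bounds differ, the two products then have different valuations, and equality follows.

Suppose $F(z_0)=0$. Apply \eqref{eq:F} to a basis with small $\df_{z_0}$. This shows that $F$ is continuous at $z_0$.

Suppose $F(z_0)>0$. The function $u_{z_0}-u'_{z_0}$ depends only on the line $\K v$, and it is not constant, because its supremum is $F$ and its infimum is $-F$. Every line contains a vector of some $\cO$-basis of $\cM_{z_0}$. By the Euclidean algorithm, any two such bases are joined by a chain in which consecutive bases share a vector. So some $\cO$-basis satisfies $(u-u')(v)>(u-u')(w)$ at $z_0$, and hence near $z_0$. There $F=u(v)+u'(w)-[v,w]$, which is continuous and subharmonic.

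By (MP), $F=0$. \qed

\subsection{Existence and convergence}

It remains to show that every sequence has a subsequence along which $u^N$ converges to a solution.

\emph{Step 1: compactness.} Work in a small coordinate rectangle around $z_0\in\Omega$, and write $\cM=\cM_{z_0}$. For $v\in\cM\setminus\{0\}$ the functions $u^N(v)$ are subharmonic and uniformly bounded above. This is clear away from $\Gamma$. Near $\Gamma$, remove the disks of radius $|\delta|/(4N)$ about the eigenvalues. On what remains $|y_N-1|\ge c$, and in case (C) also $|a|\ge e^{-CN}$. The maximum principle covers the disks.

Off the line $\sigma=0$, the bounds $|\mu_i|\le1$ and \eqref{eq:trivial} give $|u^N(v)-u^0(v)|\le|U|+o(1)$. Since $\K$ is countable, along a subsequence every $u^N(v)$ converges in $L^1_{\rm loc}(\Omega)$ and almost everywhere. The limits $u(v)$ satisfy condition 3. They satisfy conditions 1 and 4, and $\df\ge0$, almost everywhere.

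\emph{Step 2: continuity.} By Proposition \ref{prop:bound}, the matrix $\varpi^{-1}\cA_N$ and its inverse are locally bounded in $\Omega$. Since $v(y_N)$ is periodic, \eqref{eq:Y} gives $|u^N_{z^+}(v)-u^N_{z^-}(v)|\le C/N$. Hence, locally,
\begin{equation}\label{eq:lip}
|\partial_\tau u(v)|\le C,\qquad\text{with $C$ independent of $v$.}
\end{equation}
By Lemma \ref{lem:conv}, the functions $f=u(v)$ with $v\in\cM$ satisfy
\begin{equation}\label{eq:conv}
f\big((1-s)\sigma'+s\sigma'',\tau\big)\le(1-s)f(\sigma',\tau)+sf(\sigma'',\tau)+C|\sigma'-\sigma''|,\qquad 0\le s\le1.
\end{equation}
Given nearby values $\sigma$ and $\sigma'$, take $\sigma''$ on the other side of $\sigma$, at distance about $|\sigma-\sigma'|^{1/2}$. For bounded $f$ we get
\begin{equation}\label{eq:holder}
f(\sigma,\tau)\le f(\sigma',\tau)+C_f|\sigma-\sigma'|^{1/2}.
\end{equation}
Thus $u(v)$ is continuous for $v\in\cM$, and for all $v$ after clearing denominators. The relations of Step 1 therefore hold everywhere.

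It remains to prove that $E(z):=\inf\df_z$ vanishes. By condition 4, $0\le E\le3|U|$.

\emph{Step 3: $E$ is continuous.} As an infimum of continuous functions, $E$ is upper semicontinuous. Call an $\cO$-basis of $\cM$ \emph{normalized} if it has the same determinant as a fixed one. For such bases $[v,w]$ is one and the same harmonic function $H$, and
\begin{equation}\label{eq:touch}
E+H\le u(v)+u(w).
\end{equation}
By Lemma \ref{lem:birk}, for any two points off the line $\sigma=0$, some normalized basis gives equality in \eqref{eq:touch} at both points. So $f=E+H$ satisfies \eqref{eq:conv} when $\sigma',\sigma''\ne0$, and \eqref{eq:holder} when $\sigma'\ne0$. By \eqref{eq:lip} it is also Lipschitz in $\tau$. Hence $E$ is lower semicontinuous.

\emph{Step 4: $E$ is subharmonic where it is positive.} Shrink the rectangle so that $E>0$ on it. Let $v,w\in\cM$ be independent. At almost every point, the sine of the angle between the complex lines spanned by $Y_Nv$ and $Y_Nw$ is
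\[
\exp\big(-N(\df_z(v,w)+o(1))\big)\to0.
\]
The matrix in \eqref{eq:Y} is bounded and has a bounded inverse, so it stretches these two vectors by asymptotically equal factors. The difference quotients of $u^N(v)-u^N(w)$ with step $\delta/N$ therefore tend to zero, boundedly and almost everywhere. It follows that $\partial_\tau(u(v)-u(w))=0$. For dependent vectors this holds by condition 1.

Fix $u_*=u(v_*)$ with $v_*\in\cM\setminus\{0\}$. We have shown that
\[
u(v)=u_*+g_v(\sigma),\qquad\text{and hence}\qquad E+H=2u_*+g(\sigma),
\]
with continuous functions $g_v$ and $g$. Let $\chi(\tau)\ge0$ be a test function with integral one. Choose a continuous $W(\sigma)$ with $W''=\int\chi\,\Delta u_*\,d\tau$. By condition 3, $W+g_v$ is convex for every $v\in\cM\setminus\{0\}$.

By \eqref{eq:touch} and Lemma \ref{lem:birk}, $2W+g$ lies below a convex function that agrees with it at any two prescribed nonzero values of $\sigma$. Being continuous, $2W+g$ is convex. Thus $\int\chi\,\Delta(E+H)\,d\tau\ge0$ for all such $\chi$, and $E$ is subharmonic.

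By (MP), $E=0$. This is condition 2, and Theorem \ref{thm:limit} is proved. \qed

\section{Solution to the NLS equation}\label{sec:solution}

We now prove Theorem \ref{thm:main}. Fix $(x,t)\in\cR$ and take $R$ from Proposition \ref{prop:bound}.

\begin{proof}[Proof of (i)]
The matrix $K_N$ is bounded for $|z|\ge R$. By \eqref{eq:jump}, its jump across the real rays is $O(e^{-\pi N|z|})$. Cauchy's formula shows that every coefficient of the expansion $K_N\sim\sigma_3+\sum_{n\ge1}K^{(n)}z^{-n}$ is bounded, uniformly near $(x,t)$. From $\epsilon\partial_xK_N=[L,K_N]$ and $K_N^2=I$ we get
\[
K^{(1)}=iQ,\qquad \epsilon\partial_xK^{(n)}=-i[\sigma_3,K^{(n+1)}]+[Q,K^{(n)}].
\]
By induction all $(\epsilon\partial_x)^jK^{(n)}$ are bounded, and so are all $(\epsilon\partial_x)^j\psi_N$. Equation \eqref{eq:NLS} controls the time derivatives.
\end{proof}

\begin{proof}[Proof of (ii)]
Precompactness follows from (i). Let $\varphi$ be a limit point, and let $\Phi(X,T;z)$ be the fundamental solution of its Lax pair. Pass to a subsequence along which $K_N\to K$ and $\cA_N\to\cA$ at $(x_N,t_N)$. The jumps across $\R$ vanish in the limit. So $\cA$ is entire, and $K$ is holomorphic for $R<|z|\le\infty$ with $K(\infty)=\sigma_3$.

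By \eqref{eq:AM}, $K_N(z^+)\cA_N(z)=\cA_N(z)K_N(z^-)$. Hence $\cA$ commutes with $K$, and
\[
\cA=\alpha I+\beta K,\qquad \alpha=\tfrac12\tr\cA,
\]
with $\beta$ holomorphic for $|z|>R$. The function $\cD=\beta^2=\alpha^2-\det\cA$ is entire.

We next compute $\cD$. By Cauchy's formula, $K_N$ is close to $\sigma_3$ for $|z|\ge R_1$, where $R_1$ is independent of $N$. We have $2M_{11}M_{22}=1+(K_N)_{11}$ and $M_{21}/M_{11}=(K_N)_{21}/(1+(K_N)_{11})$. So $N^{-1}\log|M_{11}|$ is harmonic in $\C_+\cap\{|z|>R_1\}$ and differs from $N^{-1}\log|m_1|$ by $O(1/N)$. By Theorem \ref{thm:limit} it converges to
\[
G=u(e_1)-\Im\theta-U\ \text{ in case (S)},\qquad G=u(e_1)-\Im\theta\ \text{ in case (C)}.
\]
Consequently $M_{11}(z^+)/M_{11}(z^-)\to e^{2\delta\partial_zG}$. Applying \eqref{eq:AM} to $m_1(z^-)$ gives $\alpha+\beta=d_1e^{2\delta\partial_zG}$. Since $\det\cA=d_1d_2$,
\begin{equation}\label{eq:disc}
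\cD(z;x,t)=\tfrac14\big(d_1e^{2\delta\partial_zG}-d_2e^{-2\delta\partial_zG}\big)^2 .
\end{equation}
Thus $\cD$ is determined by Problem \ref{prob} and depends only on $(x,t)$.

The function $\cD$ is not identically zero. Indeed $G=O(1/|z|)$, so $\partial_zG\to0$ along the ray $\arg z=\pi/4$, whereas $\omega$ does not tend to $1$ along that ray. The symmetries in Lemma \ref{lem:shift} show that $\cD\ge0$ on $\R$ in case (S), and $\cD\le0$ on $\R$ in case (C). All zeros of $\cD$ in $|z|>R$ have even order. We define $P(z;x,t)$ as the monic polynomial with a simple root at each zero of odd order. It is real and has no real roots.

Let $\Pi=S^2P$ be the monic polynomial formed by all zeros of $\cD$ in $|z|\le R$, with multiplicity. Then $\cD=\Pi f^2$, where $f$ is entire and has no zeros in $|z|\le R$. The function $\beta/f$ is a single-valued square root of $\Pi$ for $|z|>R$. So $\deg\Pi=2n$, and we choose the sign of $f$ so that $\beta/f\sim z^n$. The matrix
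\[
\cL(z;0,0)=\frac{\cA-\alpha I}{f}=\sqrt\Pi\,K
\]
is entire: the first expression is regular for $|z|\le R$, and the second for $|z|>R$.

Set $\cL(z;X,T)=\Phi\,\cL(z;0,0)\,\Phi^{-1}$. It is entire, satisfies the Lax equations, and has square $\Pi I$. Moreover $\Phi K\Phi^{-1}$ is the limit of $K_N$ at $(x_N+X/N,t_N+T/N)$, so it tends to $\sigma_3$ at infinity. By Liouville's theorem, $\cL$ is a polynomial with leading term $z^n\sigma_3$.
\end{proof}

\begin{proof}[Proof of (iii)]
For $z\notin\R$, the functions $(\frac12\tr\cA_N)^2-\det\cA_N$ converge to $\cD(z;x,t)$ along every sequence $(x_N,t_N)\to(x,t)$, and they are locally bounded. Hence $\cD$ is continuous in $(x,t)$, locally uniformly in $z$. The radius $R$ is locally uniform, so Hurwitz's theorem bounds $\deg\Pi$ locally.

Under perturbation, a zero of odd order leaves at least one zero of odd order nearby. So $\deg P$ is lower semicontinuous. Being locally bounded and integer-valued, it is locally constant on an open dense set. The same observation shows that the roots are continuous there.
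\end{proof}

\begin{remark}
In case (S) at $t=0$ we have $\cA_N=\cB$. Then \eqref{eq:B} gives $\cD=z^2\cosh^2x+1$ and $P=z^2+\sech^2x$. This is the curve of the plane wave of amplitude $\sech x$, as it should be.
\end{remark}

\section{Connection to the modulation theory}\label{sec:whitham}

The Whitham equations are usually derived by averaging over an invariant torus \cite{FFM}. Our limit points may be resonant or degenerate, so we compute their averages directly.

\begin{lemma}\label{lem:avg}
Let $\varphi$ be a limit point at $(x,t)$ as in Theorem \ref{thm:main}(ii). There is $C=C(k,x,t)$ such that, for all $\ell>0$,
\[
\Big|\frac1\ell\int_0^\ell I_k[\varphi](X,0)\,dX-p_k\Big|+\Big|\frac1\ell\int_0^\ell J_k[\varphi](0,T)\,dT-q_k\Big|\le\frac C\ell.
\]
\end{lemma}

\begin{proof}
The eigenline of $\cL$ with eigenvalue $S\sqrt P$ is spanned by $(1,\fm)^{\mathsf T}$, where $\fm=\cL_{21}/(S\sqrt P+\cL_{11})$. For each $(X,T)$, $\fm$ is a meromorphic function on $\Sigma$ of degree at most $2n$. The Lax flow preserves this line. Near $\infty^+$, $\fm$ therefore has the Riccati series as its Taylor series. The uniform bound on $K_N$ gives $|\fm|\le1$ on a fixed neighborhood of $\infty^+$.

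Let $\phi$ be a nonzero solution of the Lax pair in this line. For fixed $(X,T)$ consider the single-valued function
\[
F=\log\frac{|\phi(X,T)|}{|\phi(0,0)|}-X\,\Im p-T\,\Im q
\]
on $\Sigma$. By \eqref{eq:dens}, near $\infty^+$ it equals
\begin{equation}\label{eq:Finf}
\Im\sum_{k\ge1}z^{-k}\int_{(0,0)}^{(X,T)}\big((I_k-p_k)\,dX+(J_k-q_k)\,dT\big)+\frac12\log\frac{1+|\fm(X,T)|^2}{1+|\fm(0,0)|^2}.
\end{equation}
The growing terms cancel in the same way at $\infty^-$. So $F$ is smooth on $\Sigma$ and $F(\infty^+)=0$.

The Laplacian of $F$ is the difference of the pullbacks of the Fubini--Study form by $\fm(X,T)$ and $\fm(0,0)$. Its total variation is at most $Cn$, and its density near $\infty^+$ is bounded in the coordinate $1/z$. Green's representation on the fixed surface $\Sigma$ then bounds $F$ near $\infty^+$, uniformly in $X,T$ and $\varphi$. Hence each integral in \eqref{eq:Finf} is uniformly bounded.
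\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:whitham}]
Let $I_k^{N,\ell}(x,t)$ be the average of $I_k[\psi_N](\cdot,t)$ over $[x,x+\ell/N]$. By Theorem \ref{thm:main}(i) these functions are locally bounded as $N\to\infty$, with a bound independent of $\ell$. Also $I_k^{N,\ell}-I_k[\psi_N]\to0$ in distributions. Lemma \ref{lem:avg} gives
\[
\limsup_{N\to\infty}|I_k^{N,\ell}(x,t)-p_k(x,t)|\le C(k,x,t)/\ell
\]
at every point of $\cR$. In particular $p_k$ is measurable and locally bounded. Let $N\to\infty$ and then $\ell\to\infty$. Fatou's lemma and dominated convergence give $I_k[\psi_N]\rightharpoonup p_k$.

Averaging in $t$ gives $J_k[\psi_N]\rightharpoonup q_k$ in the same way. Passing to the limit in $\partial_tI_k=\partial_xJ_k$ proves \eqref{eq:whitham}.
\end{proof}

The kinetic equation of soliton gases is obtained from \eqref{eq:whitham} by sending the genus to infinity \cite{El,ET}. For the two families considered here, Theorem \ref{thm:main} shows that the genus stays bounded on compact subsets of $\cR$, although the number of solitons diverges.

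\appendix
\section{Technical results}\label{app}

\subsection{Proof of Lemma \ref{lem:two}}

We double the variables as in Ishii and Lions \cite{IL}. After rescaling, $z_*=0$ and $\rho=\eta=1$. On the closed bidisk, maximize
\[
\Theta(z,\zeta)=f_1(z)+f_2(\zeta)-20(|z|^2+|\zeta|^2)-\big(100|z-\zeta|-25|z-\zeta|^2\big).
\]
The last bracket is nonnegative. Comparison with $\Theta(0,0)$ shows that $|z|^2+|\zeta|^2\le1/5$ at a maximum.

Suppose $z\ne\zeta$ there, and put $\xi=(z-\zeta)/|z-\zeta|$. Consider $w\mapsto\Theta(z+\xi w,\zeta-\xi\bar w)$ near $w=0$. The distance between the two arguments is $|z-\zeta|+2\Re w$. The Laplacian in $w$ is therefore at least $-160+200>0$, which is impossible at a maximum.

So the maximum is attained at some $(z_0,z_0)$. The inequality $\Theta(z,\zeta)\le\Theta(z_0,z_0)$ gives \eqref{eq:two1}. Setting one of the two variables equal to $z_0$ gives \eqref{eq:two2}. \qed

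\subsection{Approximate convexity}

\begin{lemma}\label{lem:conv}
Let $f$ be subharmonic on a rectangle, with $|\partial_\tau f|\le C_1$. Then \eqref{eq:conv} holds on any smaller rectangle, with a constant depending only on $C_1$ and the rectangles.
\end{lemma}

\begin{proof}
Radial mollifications of $f$ converge to $f$ pointwise, so we may assume that $f$ is smooth. Mollify $f$ in $\tau$ at a scale $l$ comparable to $|\sigma'-\sigma''|$. The result $f_l$ satisfies $|f_l-f|\le Cl$ and $\partial_\sigma^2f_l\ge-\partial_\tau^2f_l\ge-C/l$. So $f_l$ exceeds its chord over $[\sigma',\sigma'']$ by at most $Cl$.
\end{proof}

\subsection{A basis adapted to two points}

The following lemma is a form of the Birkhoff factorization.

\begin{lemma}\label{lem:birk}
Let $\sigma(z_1),\sigma(z_2)\ne0$. Suppose that $u_{z_1}$ and $u_{z_2}$ satisfy condition 1 of Problem \ref{prob} and $\df\ge0$. Then every free $\cO$-module $\cM\subset\K^2$ of rank two has an $\cO$-basis that minimizes both $\df_{z_1}$ and $\df_{z_2}$ among all bases of $\K^2$. This basis can be chosen normalized.
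\end{lemma}

\begin{proof}
Vectors whose values under $u_{z_i}$ are distinct modulo $\sigma(z_i)\mathbb Z$ are linearly independent. So $u_{z_i}$ takes values in at most two cosets of this group. Hence $\df_{z_1}+\df_{z_2}$ takes only finitely many values below any bound. Choose an $\cO$-basis $(v,w)$ of $\cM$ that minimizes it. Multiplying $v$ or $w$ by a unit does not change $\df$, which gives the last assertion.

We claim that, for $i=1,2$ and all $f,g\in\K$,
\begin{equation}\label{eq:orth}
u_{z_i}(fv+gw)=\max\{u_{z_i}(fv),u_{z_i}(gw)\}.
\end{equation}
Suppose this fails for $i=1$, say. It still fails when $f$ and $g$ are replaced by their leading monomials, which are units. Absorbing them, we may assume $u_{z_1}(v+w)<u_{z_1}(v)=u_{z_1}(w)$. Of the two vectors $v,w$, replace one with the larger value of $u_{z_2}$ by $v+w$. This lowers $\df_{z_1}$ and does not raise $\df_{z_2}$, a contradiction.

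Now let $v'=fv+gw$ and $w'=f'v+g'w$ be any basis of $\K^2$. By \eqref{eq:orth},
\[
\nu_{z_i}(fg'-f'g)+u_{z_i}(v)+u_{z_i}(w)\le u_{z_i}(v')+u_{z_i}(w').
\]
This says that $\df_{z_i}(v,w)\le\df_{z_i}(v',w')$.
\end{proof}

\end{document}
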